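\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{qest*}{Question}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\let\epsilon\varepsilon

\title[]{Topological universality\\ of a non-collapsed Ricci-limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge 10$ we exhibit a single $d$-dimensional space $X$, homeomorphic to a sphere, such that every finite simply connected complex of dimension at most $d/2-2$ is realized, through degree $d/2$, by a non-collapsing sequence of closed $d$-manifolds with $\Ric\ge d-1$ converging to $X$. In particular, lower bounds on Ricci curvature and volume allow infinitely many homotopy types of rational homology spheres. Countable complexes are realized in the same way by complete manifolds with positive Ricci curvature and Euclidean volume growth.
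\end{abstract}
\maketitle

\section*{Introduction}

A basic problem in the theory of Cheeger and Colding \cite{CC} is to understand the topology of closed $d$-manifolds satisfying
\begin{equation}\label{assumptions}
\Ric_{M_i}\ge -(d-1),\qquad \mathrm{diam}(M_i)\le D,\qquad \vol(M_i)\ge v>0,
\end{equation}
and how much of it is recorded by a Gromov--Hausdorff limit $X$. With sectional curvature in place of Ricci curvature, finitely many homeomorphism types occur, and $M_i$ is eventually homeomorphic to $X$ \cite{GPW,PerAlex}. Under \eqref{assumptions}, such stability persists if $d=3$ \cite{Simon,BPS} or if $X$ is a smooth Riemannian manifold \cite{CC}. In general there is some control on the fundamental group: it takes finitely many values \cite{AndShort}, and it eventually surjects onto $\pi_1(X)$ \cite{PW}. Brena \cite{Brena}, answering a question of Pan \cite{Pan}, showed that it is not determined by $X$; see also \cite{Otsu} and, for the K\"ahler--Einstein setting, \cite{BB}.

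Less is known in higher degrees. Perelman \cite{Per97} showed that \eqref{assumptions} does not bound the second Betti number, and Menguy \cite{Menguy} obtained infinite topological type with positive Ricci curvature and Euclidean volume growth. Both insert many copies of one fixed block. This leaves open, for instance, whether \eqref{assumptions} bounds the order of torsion classes, or whether it allows finitely many homotopy types once the Betti numbers are bounded. Arbitrary torsion is compatible with positive Ricci curvature \cite{CW,Reiser}, but those constructions give no uniform volume bound. One is led to the following extension of Pan's question.

\begin{qest*}
Apart from the fundamental group, which homotopy invariants of $M_i$ are bounded in terms of $d,D,v$, or are determined by $X$?
\end{qest*}

We show that, for simply connected manifolds and almost up to the middle dimension, there are none.

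Let $K$ be a finite simplicial complex with $2\dim K\le d-4$. Its smooth regular neighborhood in $\RR^{d+1}$ is unique up to diffeomorphism (see \cite{Hirsch}), and we call its boundary $M_K$. By general position, the projection $M_K\to K$ is an isomorphism on $\pi_j$ for $j\le d/2$ and has a homotopy section. For $\eta\in(0,1)$, let $X_\eta$ be the spherical join of $S^{d-3}$ and $\eta S^2$, that is, the completion of
\begin{equation}\label{join}
dt^2+\cos^2(t)\,ds_{d-3}^2+\eta^2\sin^2(t)\,ds_2^2,\qquad t\in(0,\pi/2),
\end{equation}
where $ds_k^2$ is the unit round metric. It is homeomorphic to $S^d$ and has curvature at least $1$ in the sense of Alexandrov.

\begin{thm*}
For every $d\ge 10$ there are $\eta,v>0$, depending only on $d$, such that the following hold for every simply connected simplicial complex $K$ with $2\dim K\le d-4$.
\begin{itemize}
\item[(a)] If $K$ is finite, then $M_K$ carries metrics $g_i$ with
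\[
\Ric_{g_i}\ge d-1,\qquad \vol(M_K,g_i)\ge v,\qquad (M_K,g_i)\xrightarrow{GH}X_\eta .
\]
\item[(b)] If $K$ is countable, then there are a complete $d$-manifold $M$ with
\[
\Ric_M>0,\qquad \vol(B_R(p))\ge vR^d\quad\text{for all }p\in M,\ R>0,
\]
and a map $M\to K$ that is an isomorphism on $\pi_j$ for all $j\le d/2$.
\end{itemize}
\end{thm*}

The point is that neither $v$ nor the limit depends on $K$. We list some special cases.
\begin{itemize}
\item For $K=S^2\cup_k e^3$, the manifold $M_K$ is a simply connected rational homology sphere with $H_2=\ZZ/k\ZZ$. Thus $X_\eta$ is a non-collapsed limit of pairwise homotopy inequivalent rational homology spheres with $\Ric\ge d-1$.
\item If $K$ is a closed simply connected stably parallelizable manifold, then $M_K=K\times S^{d-\dim K}$. All of these products converge to the same space.
\item Any countable abelian groups $G_2,\dots,G_k$ are the groups $\pi_2,\dots,\pi_k$ of a complete manifold of dimension $2k+6$ with positive Ricci curvature and Euclidean volume growth. (Take the $(k+1)$-skeleton of a product of Eilenberg--MacLane spaces.) For example, $\pi_2=\mathbb{Q}$ occurs in dimension $10$. In contrast, the fundamental group of such a manifold is finite \cite{Li,AndTop}.
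\end{itemize}

Some hypothesis on $\pi_1(K)$ is necessary, because in both (a) and (b) the volume bound controls the order of the fundamental group. We do not treat non-trivial finite groups, and we do not claim that the dimension range is optimal. The constant $\eta$ cannot be close to $1$, by \cite{Per94}.

\subsection*{Overview of the example}
All our manifolds have the form $\partial(W\times D^3)$. They are $S^2$-bundles over a manifold $W$, with fibers shrinking to points along $\partial W$. Small fibers turn the warping function into a weight on $W$, as in \cite{Lott}. The difficulty is that the admissible size of the fibers, and with it the volume, normally degenerates as $W$ becomes more complicated.
\begin{itemize}
\item[(i)] We show that a handle of index at least $3$ can be removed from $W$ by a local change of the weighted metric. The use of a warped $S^2$ for local changes of topology is due to Hupp--Naber--Wang \cite{HNW}. Zhou \cite{Zhou} used it to cut holes around points, and Reiser--Tripaldi \cite{RT} performed weighted surgery on round totally geodesic spheres. We need to allow arbitrary discs that reach the boundary.
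\item[(ii)] We take a translation invariant metric of positive Ricci curvature and Euclidean volume growth on $\RR^{d-3}\times\RR^3$, of a kind that goes back to \cite{KW}. Here $W$ is a half-space, and we give it a periodic handle decomposition near its boundary. The handles are removed once and for all, periodically. Every partial removal is then locally isometric to one of finitely many stages of this single construction. Hence one size of the fibers works for all of them.
\item[(iii)] We prove that partial removals produce every simply connected homotopy type of dimension at most $d/2-2$.
\end{itemize}
This gives (b). For (a), we insert a very small copy of the result along the singular set of $X_\eta$, which is also where the topology sits in \cite{Per97}.

\section*{Removing a handle}

For a metric $g$ and a smooth function $f$ on a manifold $W$, set
\[
\cR(g,f)=\Ric_g+\nabla^2f-\tfrac12\,df\otimes df .
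\]
Let $w=e^{-f/2}$ and $\eta>0$. The Ricci tensor of $g+\eta^2w^2ds_2^2$ on $W\times S^2$ has no mixed terms and equals $\cR(g,f)$ on $TW$. On unit vectors tangent to $S^2$ it equals
\begin{equation}\label{vertical}
\frac{1}{\eta^2w^2}-\frac{\Delta w}{w}-\frac{|dw|^2}{w^2}.
\end{equation}
Second fundamental forms refer to the outer normal, and are positive for Euclidean balls. We call $(g,f)$ \emph{admissible} if $\cR(g,f)>0$ and $\partial W$ is strictly convex.

\begin{thm}\label{thm:handle}
Let $W$ be obtained from $W'$ by attaching a handle of index $c\ge3$, and let $U\subseteq W$ be an open neighborhood of the handle. If $(g,f)$ is admissible on $W$, then $W'$ carries an admissible pair that coincides with $(g,f)$ outside $U$.
\end{thm}

Let $\ell=\dim W$, and let $\Sigma$ be the cocore, a disc of dimension $p=\ell-c$ with $\partial\Sigma\subseteq\partial W$. If we delete a thin open tube around $\Sigma$ and round the corner, we recover $W'$, up to a diffeomorphism that is the identity outside $U$. We construct the pair on this manifold.

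\subsection*{Reduction to a model}
Let $\sigma$ be the distance from $\partial W$, so that $g=d\sigma^2+g_\sigma$ near $\partial\Sigma$. After an isotopy supported in $U$, we can choose a tube $\Sigma\times\{y\in\RR^c:|y|\le r_*\}\subseteq U$ that is a product with respect to this collar.

We replace $y$ by $A(x)y$, where $A:\Sigma\to GL(c)$ is independent of $\sigma$ near $\partial\Sigma$ and is uniformly close to the inverse square root of $G^{ij}=\langle dy^i,dy^j\rangle_g$. After shrinking $r_*\le1$, the new matrix $G$ has eigenvalues in $[0.9,1.1]$ on the tube. Put $r=|y|$. Fix a metric $g_\Sigma$ of the form $d\sigma^2+g_{\partial\Sigma}$ near $\partial\Sigma$, and let $g_0=g_\Sigma+|dy|^2$.

For any $r_1,\zeta\in(0,1)$ there is a cut-off function $\tau(r)\in[0,1]$ that vanishes for $r\ge r_1$, equals $1$ near $r=0$, and satisfies $|r\tau'|+|r^2\tau''|\le\zeta$. Let $\psi(r)$ be a smooth function equal to $-\log r$ for $r\le r_*/2$ and vanishing near $r_*$ and outside the tube. For $r_1<r_*/2$ and $\epsilon\in(0,1/2)$ we define, on $W\setminus\Sigma$,
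\begin{gather*}
g_\tau^{-1}=(1-\tau)g^{-1}+\tau g_0^{-1},\qquad f_\tau=(1-\tau)f,\\
\tilde g=e^{2\epsilon\psi}g_\tau,\qquad \tilde f=f_\tau+(\ell-2)\epsilon\psi .
\end{gather*}

\begin{lem}\label{lem:model}
For suitable $\epsilon,\zeta,r_1$, we have $\cR(\tilde g,\tilde f)>0$, and $\partial W\setminus\Sigma$ is weakly convex for $\tilde g$.
\end{lem}

\begin{proof}
Below, $C$ is independent of $\epsilon,\zeta,r_1$. In the conformal change formula, the Hessian of $\psi$ coming from $\Ric_{\tilde g}$ cancels the one coming from $\tilde f$. Computing norms and Laplacians with $g_\tau$, we get
\begin{equation}\label{conformal}
\cR(\tilde g,\tilde f)\ge\cR(g_\tau,f_\tau)-\epsilon\Big(\Delta\psi+C|d\psi|\big(\epsilon|d\psi|+|df_\tau|\big)\Big)g_\tau .
\end{equation}
In fixed coordinates $(x,y)$, the first derivatives of $g_\tau$ and $f_\tau$ are $O(1+\zeta/r)$, and the second derivatives are $O(1+\zeta/r^2)$. Thus
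\[
\cR(g_\tau,f_\tau)\ge -C(1+\zeta/r^2)\,g_\tau .
\]
The matrix $G_\tau=(1-\tau)G+\tau I$ has eigenvalues in $[0.9,1.1]$. Since $c\ge3$, every unit vector $\hat y\in\RR^c$ satisfies $\operatorname{tr}G_\tau-2G_\tau(\hat y,\hat y)\ge 2\cdot0.9-1.1=0.7$. Hence $\Delta\psi\le-(0.7-C(r+\zeta))r^{-2}$ for $r\le r_*/2$.

By \eqref{conformal}, there is $r_0>0$ such that, for all small $\epsilon$ and $\zeta$,
\[
\cR(\tilde g,\tilde f)\ge\cR(g_\tau,f_\tau)+\frac{\epsilon}{2r^2}\,g_\tau\qquad\text{for }r\le r_0 .
\]
We take $r_1<r_0$. For $r\ge r_0$ we then have $\tau=0$, and positivity holds once $\epsilon$ is small. We fix such an $\epsilon$. For $r_1\le r\le r_0$, positivity follows from $\cR(g,f)>0$. For $r\le r_1$, the right-hand side is at least $(\epsilon/2-C\zeta-Cr_1^2)r^{-2}g_\tau$, which is positive if $\zeta$ and $r_1$ are small.

In the collar, $r$ is independent of $\sigma$. So $g_\tau=d\sigma^2+k_\sigma$ with $\partial_\sigma k_\sigma^{-1}=(1-\tau)\partial_\sigma g_\sigma^{-1}$, which is non-negative at $\sigma=0$. Thus the boundary is weakly convex for $g_\tau$. The same is true for $\tilde g$, because $\partial_\sigma\psi=0$.
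\end{proof}

\subsection*{Making the tube convex}
Set $m=c-1\ge2$, $\mu=\epsilon/(1-\epsilon)$ and $t=r^{1-\epsilon}/(1-\epsilon)$. Where $\tau=1$, our pair is
\begin{equation}\label{warped}
\tilde g=dt^2+a(t)^2g_\Sigma+b(t)^2ds_m^2,\qquad \tilde f=F(t),
\end{equation}
with $a=((1-\epsilon)t)^{-\mu}$, $b=t/(1+\mu)$ and $F=(\ell-2)\log a$. We keep $a$, and we modify $b$ and $F$ for small $t$ by prescribing
\[
\gamma=t\,\frac{b'}{b},\qquad \chi=t\Big(p\,\frac{a'}{a}+m\,\frac{b'}{b}-F'\Big).
\]
Initially, $\gamma=1$ and $\chi=\chi_0:=m+(m-1)\mu$.

Let a dot denote the derivative with respect to $z=-\log t$. By the formulas for doubly warped products, $\cR$ is block diagonal. On unit vectors tangent to the three factors in \eqref{warped}, the tensor $t^2\cR$ equals, respectively,
\begin{align}
&\dot\chi+Q(\gamma,\chi),\quad\text{where } Q(\gamma,\chi)=\chi-p\mu^2-m\gamma^2-\tfrac12(\chi+p\mu-m\gamma)^2,\label{radial}\\
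&(\chi-1)\mu+t^2a^{-2}\Ric_{g_\Sigma},\label{along}\\
&(m-1)\,t^2/b^2+\dot\gamma-(\chi-1)\gamma.\label{normal}
\end{align}
We will always have $\chi\ge\chi_0>2$. Hence \eqref{along} stays positive if the modification starts at a small enough $t$. By Lemma \ref{lem:model}, $Q(1,\chi_0)>0$, so we can choose $\gamma_0\in(1,1+\mu)$ with $Q(\cdot,\chi_0)>0$ on $[1,\gamma_0]$.

First, as $z$ increases, we let $\gamma$ increase smoothly from $1$ to $\gamma_0$ and then remain constant, while $\chi=\chi_0$. Then \eqref{radial} is positive. The $z$-derivative of $\log(t/b)$ is $\gamma-1$, so $t/b\ge1+\mu$, and $t/b\to\infty$ as $z\to\infty$. Since $\chi_0-1=(m-1)(1+\mu)$, the quantity \eqref{normal} is at least $(m-1)(1+\mu)(1+\mu-\gamma_0)>0$.

Second, choose $\Lambda>0$ with
\[
Q(\gamma_0-\omega,\chi_0+\omega)\ge Q(\gamma_0,\chi_0)-\Lambda\omega\qquad\text{for }\omega\in[0,\gamma_0].
\]
Let $\omega(z)=e^{\Lambda z-1/z}$ for $z>0$, and let $z_1$ be the point where $\omega=\gamma_0$. For a large $z_0$ and $z\in(z_0,z_0+z_1]$, we set
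\[
\gamma=\gamma_0-\omega(z-z_0),\qquad\chi=\chi_0+\omega(z-z_0).
\]
This is a smooth continuation. Since $\dot\omega\ge\Lambda\omega$, \eqref{radial} is positive. On this interval, $\gamma,\dot\gamma,\chi$ are bounded independently of $z_0$, while $t/b\ge e^{-z_1}(t/b)|_{z=z_0}$. Therefore \eqref{normal} is positive if $z_0$ is large.

We delete the region $z>z_0+z_1$. Along the new face we have $b'=0$ and $a'<0$, and the outer normal is $-\partial_t$. So this face is weakly convex. Where \eqref{warped} holds, the old boundary is totally geodesic, and the two faces meet orthogonally.

\subsection*{Proof of Theorem \ref{thm:handle}}
We have obtained a manifold with corners on which $\cR>0$. Both faces are weakly convex, and the old face is strictly convex outside the tube.

Let $\varphi$ be a function supported in $U$ whose outer normal derivative is non-negative on both faces, and positive on the new face and on the part of the old face inside the tube. The sum of a function of $t$ and of a function of $\sigma$, the latter cut off just outside the tube, will do. Multiplying the metric by $e^{2\theta\varphi}$, with $\theta>0$ small, preserves $\cR>0$ and makes both faces strictly convex.

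It remains to round the corner. Let $\rho_1,\rho_2\le0$ be the signed distances from the faces. For large $\Lambda'$, the functions $u_i=e^{\Lambda'\rho_i}-1$ have positive definite Hessian near the corner. So does $u=u_1+u_2+\beta(u_1-u_2)$, where $\beta$ is a smooth convex function equal to $|\cdot|$ outside a small interval. Replacing our manifold by $\{u\le0\}$ near the corner gives a smooth strictly convex boundary.\qed

\section*{A periodic construction}

From now on $N=d-3$ and $n=\lfloor(d-4)/2\rfloor$, so that $n\ge3$ and $N\ge2n+1$. Let $\cT$ be the polyhedral decomposition of $\RR^N=\RR^{n+1}\times\RR^{N-n-1}$ given by the product of the unit cubical subdivision of the first factor with a linear triangulation of the second that is invariant under integer translations.

Let $T=\RR^N\times[1,\infty)$. In this section, a \emph{cell} is a set of the form $e\times\{0\}$ or $e\times[0,1]$, with $e\in\cT$. A \emph{pattern} is the union $Y$ of $T$ and of a family of cells that contains all cells of dimension at most $2$ and is closed under taking faces not in $T$. The full pattern is $Y_0=\RR^N\times[0,\infty)$.

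Thickening the cells in order of increasing dimension gives the usual handle decomposition, which we take to be $\ZZ^N$-invariant. It consists of smooth closed domains
\[
H_{-1}\subseteq H_0\subseteq\dots\subseteq H_{N+1}\subseteq\RR^{N+1}.
\]
Here $H_{-1}$ is a half-space slightly larger than $T$, and $H_j$ is obtained from $H_{j-1}$ by attaching a $j$-handle $h_E$, with smoothed corners, for each $j$-cell $E$. Two handles are disjoint unless their cells are \emph{incident}, meaning that one is a face of the other. For a pattern $Y$, the set
\[
H_Y=H_{-1}\cup\bigcup_{E\subseteq Y}h_E
\]
is a smooth regular neighborhood of $Y$. We put
\[
M_Y=\partial(H_Y\times D^3)=(H_Y\times S^2)\cup(\partial H_Y\times D^3).
\]
We identify $H_{N+1}$ with $\{(x,s)\in\RR^N\times\RR:s\ge4\}$ by an equivariant diffeomorphism. Finally, let
\[
\epsilon_0=\frac1{10N},\qquad a_0(s)=1+\epsilon_0s^{-1/2},\qquad w_0(s)=s+s^{1/2}.
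\]

\begin{thm}\label{thm:periodic}
There are $s_0,\eta_0>0$, depending only on $d$, such that for every $\eta\in(0,\eta_0]$ and every pattern $Y$ there is a complete metric $g_Y$ on $M_Y$ with the following properties.
\begin{itemize}
\item $g_Y$ has positive Ricci curvature.
\item $H_Y$ contains $\{s\ge s_0\}$, and over this set
\[
g_Y=ds^2+a_0^2|dx|^2+\eta^2w_0^2\,ds_2^2 .
\]
\item On $M_{Y_0}=\RR^3\times\RR^N$ we have $g_{Y_0}=h+\bar a^2|dx|^2$, where $h$ is a metric and $\bar a\ge1$ is a function on $\RR^3$, both rotationally symmetric.
\item If $Y$ omits only finitely many cells, then $(M_Y,g_Y)$ and $(M_{Y_0},g_{Y_0})$ coincide outside compact sets.
\end{itemize}
\end{thm}

\subsection*{The background metric}
We begin with a compact version of the background, which will also be used in the proof of (a). For small $\delta>0$ and $t\in[\arcsin(4\delta),\pi/2]$, set
\begin{equation}\label{background}
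u=\Big(\frac{\delta}{\sin t}\Big)^{1/2},\qquad a=\cos(t)\,\frac{1+\epsilon_0u}{1+\epsilon_0\sqrt\delta},\qquad w=\sin(t)\,(1+u).
\end{equation}
Then $u\le1/2$, and $g=dt^2+a^2ds_N^2$ and $f=-2\log w$ are smooth on the disc $D^{N+1}$ centered at $t=\pi/2$.

\begin{lem}\label{lem:background}
There are $c_0,C_0>0$, depending only on $N$, such that
\[
\cR(g,f)\ge\big(N+2+u(c_0\cot^2t-C_0)\big)\,g .
\]
Moreover, \eqref{vertical} is at least $(\eta^{-2}-2)w^{-2}$.
\end{lem}

\begin{proof}
Write $k=\cot t$, $\lambda=\epsilon_0u/(1+\epsilon_0u)$ and $\nu=u/(1+u)$. Then $\epsilon_0u/2\le\lambda\le\epsilon_0u$ and $2u/3\le\nu\le1/3$. From $u'=-uk/2$ and $u''=u(\frac34k^2+\frac12)$ we find
\begin{align*}
\frac{a'}a&=-\tan t-\tfrac12\lambda k,&\frac{a''}a&=-1+\lambda\big(\tfrac34k^2+\tfrac32\big),\\
\frac{w'}w&=k\big(1-\tfrac12\nu\big),&\frac{w''}w&=-1-\nu\big(\tfrac14k^2-\tfrac12\big).
\end{align*}
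In the direction $\partial_t$, the tensor $\cR$ equals
\[
-N\frac{a''}a-2\frac{w''}w\ge N+2-Cu+uk^2\big(\tfrac13-\tfrac34N\epsilon_0\big).
\]
Since $u-\sqrt\delta=u(1-\sqrt{\sin t})\le u\cos^2t$, we have $a^{-2}\ge\cos^{-2}t-2\epsilon_0u$. So, in the directions tangent to $S^N$, the tensor $\cR$ equals
\[
-\frac{a''}a+(N-1)\frac{1-(a')^2}{a^2}-2\frac{a'w'}{aw}\ge N+2-Cu+\lambda k^2\big(\tfrac56-\tfrac34-\tfrac14(N-1)\lambda\big).
\]
Both final brackets exceed $1/15$, and there are no mixed terms. This proves the first claim. For the second, \eqref{vertical} equals
\[
\frac{\eta^{-2}-(w')^2}{w^2}-\frac{w''}{w}-N\frac{a'w'}{aw},
\]
and we have $0\le w'\le5/4$, $w''\le0$ and $a'\le0$.
\end{proof}

Now put $t=\delta s$, divide $g$ by $\delta^2$ and $w$ by $\delta$, and let $\delta\to0$. We obtain, with locally smooth convergence, the pair
\[
g_{N+1}=ds^2+a_0^2|dx|^2,\qquad f_{N+1}=-2\log w_0\qquad\text{on }H_{N+1}=\{s\ge4\}.
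\]
By Lemma \ref{lem:background}, it satisfies $\cR\ge c_0s^{-5/2}g_{N+1}$, and \eqref{vertical} is positive if $\eta^2<1/2$. As $a_0'<0$, the boundary is strictly convex. So the pair is admissible.

\subsection*{Finitely many local models}
Choose, invariantly under $\ZZ^N$, bounded open neighborhoods $U_E$ of the handles $h_E$ whose closures are disjoint for non-incident cells. All of them lie in $\{s<s_0-1\}$, for some $s_0>5$.

For $j=N+1,\dots,3$, we apply Theorem \ref{thm:handle} to one $j$-handle in each orbit, and we translate the result. This gives invariant admissible pairs $(g_j,f_j)$ on $H_j$, for $2\le j\le N+1$. The pairs of indices $j-1$ and $j$ agree outside the sets $U_E$ with $\dim E=j$. No pattern has entered these choices.

\begin{lem}\label{lem:local}
There is $r_\sharp>0$ such that, for every pattern $Y$, the manifold $H_Y$ has a weighted metric with the following property. On every open set of Euclidean diameter less than $r_\sharp$, the weighted manifold $H_Y$ coincides with $(H_j,g_j,f_j)$, for some $j\in\{2,\dots,N+1\}$. Away from the sets $U_E$ with $E\not\subseteq Y$, it coincides with $(H_{N+1},g_{N+1},f_{N+1})$.
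\end{lem}

\begin{proof}
By periodicity, the sets $U_E$ of non-incident cells are at distance at least some $r_\sharp>0$ from each other. Let $O$ be open, with diameter less than $r_\sharp$. The cells $E$ such that $U_E$ meets $O$ are pairwise incident, so they form a chain. Those contained in $Y$ form an initial segment of the chain, which includes all its cells of dimension at most $2$.

Hence there is $j\in\{2,\dots,N+1\}$ such that a cell of the chain lies in $Y$ if and only if its dimension is at most $j$. Then $H_Y\cap O=H_j\cap O$, and we use $(g_j,f_j)$ on this set.

If $j<j'$ both have this property, the chain has no cell with dimension in $(j,j']$, so the two pairs agree on $O$. An index that works for $O$ also works for every open subset of $O$. The local definitions therefore agree on overlaps.
\end{proof}

\subsection*{Closing the fibers}
Fix $j\in\{2,\dots,N+1\}$ and write $w=e^{-f_j/2}$. For small $\eta$, the metric $g_j+\eta^2w^2ds_2^2$ on $H_j\times S^2$ has positive Ricci curvature. Indeed, \eqref{vertical} is positive on $\{s\le s_0\}$ by periodicity, and on $\{s\ge s_0\}$ by the above.

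Regard $D^3$ as the ball $\{\theta\le\pi/3\}$ in the unit sphere $S^3$, where $\theta$ is the distance from a pole. Let $g_\partial$ be the metric of $\partial H_j$, and let $\rho=2\eta/\sqrt3$. On $\partial H_j\times D^3$ we consider $e^{2\phi}\hat g$, where
\[
\hat g=g_\partial+\rho^2w^2ds_3^2,\qquad\phi=\kappa\rho\big(\cos\theta-\tfrac12\big)\ge0,
\]
and $\kappa\in(0,1)$. This metric and the previous one induce the same metric on $\partial H_j\times S^2$.

In the following estimates $C$ is independent of $\rho$. The warped product formulas give
\[
\Ric_{\hat g}\ge-C\hat g,\qquad|d\phi|\le C,\qquad\nabla^2\phi\le C\hat g,\qquad\Delta\phi=-\frac{3\kappa\cos\theta}{\rho w^2}.
\]
For the third bound, note that $\nabla^2\phi$ vanishes on the first factor, equals $-\kappa\rho\cos\theta\,ds_3^2$ on the second, and has mixed part $O(|d\log w|\,|d\phi|)$. By the conformal change formula,
\[
\Ric_{e^{2\phi}\hat g}\ge\Big(\frac{3\kappa}{2\rho w^2}-C\Big)\hat g .
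\]
The sum of the two second fundamental forms along $\partial H_j\times S^2$ is block diagonal. On unit vectors tangent to the two factors it equals, respectively,
\[
\mathrm{II}_{\partial H_j}-\frac{\sqrt3\,\kappa}{2w}\qquad\text{and}\qquad\frac1{\sqrt3\,\rho w}+O(1).
\]
We choose first $\kappa$ and then $\eta_0$ small. For $\eta\le\eta_0$ and all $j$, both pieces then have positive Ricci curvature, and this sum is positive definite.

We smooth the union by Perelman's gluing lemma \cite[Section 4]{Per97}. We recall the argument, because we need its locality. In Fermi coordinates the metric is $dr^2+k_r$, and $J=k'_{0^+}-k'_{0^-}$ is negative definite. Convolve $k_r$ in $r$ with a kernel $\vartheta'$ that is a rescaling of a fixed one, and is positive exactly on $(-\xi,\xi)$. Here $\vartheta$ increases from $0$ to $1$. For $|r|\le\xi$, the first two $r$-derivatives of the result are
\[
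(1-\vartheta)k'_{0^-}+\vartheta k'_{0^+}+o(1),\qquad\vartheta'J+(1-\vartheta)k''_{0^-}+\vartheta k''_{0^+}+o(1),
\]
as $\xi\to0$. The second derivative enters the Ricci tensor only through the term $-\frac12k''-\frac12(\operatorname{tr}k'')dr^2$. So $\vartheta'J$ contributes a non-negative tensor, which dominates all other terms where $\vartheta$ is away from $0$ and $1$. Where $\vartheta$ is close to $0$ or $1$, the other terms are close to the Ricci tensor of one of the two pieces. Finally, we interpolate with the original metric at a small fixed distance from $r=0$, where the convolutions converge in $C^2$. For small $\xi$, the Ricci curvature is positive.

\subsection*{Proof of Theorem \ref{thm:periodic}}
We use the same $\kappa$, $\eta$ and smoothing parameters for the finitely many indices $j$. We take the smoothing region so thin that its normal segments project to sets of Euclidean diameter much less than $r_\sharp$, lying in $\{s<s_0\}$.

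The closing procedure then depends only on the weighted metric in sets of diameter less than $r_\sharp$. By Lemma \ref{lem:local}, it applies to $H_Y$ with the same parameters. The resulting metric $g_Y$ is locally isometric, at a uniform scale, to one of the metrics just constructed. Hence it is complete and has positive Ricci curvature. The second and fourth properties also follow from Lemma \ref{lem:local}.

For $Y_0$, the procedure commutes with the isometries of $\RR^N$ and of $S^2$, which gives the stated form of $g_{Y_0}$. We have $\bar a\ge1$ because $a_0>1$, $\phi\ge0$, and the smoothing only takes averages.\qed

\section*{Patterns with prescribed homotopy type}

A pattern has to contain every cell of dimension at most $2$, so it is not enough to embed $K$ in $\cT$. This is where simple connectivity is used.

\begin{thm}\label{thm:pattern}
Let $K$ be a countable simply connected simplicial complex of dimension at most $n$.
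\begin{itemize}
\item There is a pattern homotopy equivalent to $K$ whose cells have dimension at most $n+1$.
\item If $K$ is finite, there is a pattern homotopy equivalent to $K$ that omits only finitely many cells.
\end{itemize}
\end{thm}

\subsection*{Absorbing the edges}

\begin{lem}\label{lem:edges}
$K$ is homotopy equivalent to a countable simplicial complex $L$, finite if $K$ is, with the following properties.
\begin{itemize}
\item The vertices of $L$ are colored by $0,\dots,n$, and adjacent vertices have different colors.
\item $L$ has a contractible subcomplex $L_0$ containing all vertices and edges.
\end{itemize}
\end{lem}

\begin{proof}
We repeatedly use the following move. If a subcomplex contains exactly two sides of a triangle, we add the third side together with the triangle. This preserves contractibility, as do increasing unions.

Attach triangulated discs to the graph $K^{(1)}$ along a free basis of its fundamental group. We obtain a contractible simplicial $2$-complex $B\supseteq K^{(1)}$. Since $K$ is simply connected, the triangulations can be chosen so that the inclusion of $K^{(1)}$ extends to a simplicial map $\varphi:B\to K$.

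Order the vertices of $B$, and let $K_1$ be the simplicial mapping cylinder of $\varphi$. It is homotopy equivalent to $K$, and $\dim K_1\le n$ because $n\ge3$. Besides those of $B$ and $K$, its edges are the vertical edges $b\,\varphi(b)$ and the diagonals $b\,\varphi(b')$, where $b<b'$ are adjacent. Over the edge $bb'$ lie the triangles $\{b,b',\varphi(b')\}$ and $\{b,\varphi(b),\varphi(b')\}$. The second degenerates if $\varphi(b)=\varphi(b')$.

Start from the union of $B$ and the cylinder over $K^{(1)}$. This subcomplex is contractible. It contains all vertices, all edges of $B$ and $K$, and some vertical edge. Once the vertical edge at one end of $bb'$ is present, our move adds the diagonal and the other vertical edge, if they are missing. As $B$ is connected, we arrive at a contractible subcomplex $K_2$ containing all edges of $K_1$.

Let $L$ be the barycentric subdivision of $K_1$, and color each barycenter by the dimension of its simplex. We enlarge the subdivision of $K_2$ by treating the simplices $\sigma\not\subseteq K_2$ in order of increasing dimension. Each has dimension at least $2$, so its subdivided boundary is connected, and the edges of that boundary are already present. We add the barycenter of $\sigma$ with one edge to $\partial\sigma$. The move then adds all the other edges from the barycenter to $\partial\sigma$. The result is $L_0$.
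\end{proof}

\subsection*{Proof of Theorem \ref{thm:pattern}}
Label the vertices $q$ of $L$ by distinct positive integers $\iota(q)$. Let $I$ be an interval with integer endpoints containing all labels if $L$ is finite, and let $I=[0,\infty)$ otherwise. Since $N-n-1\ge n$, the triangulation of $\RR^{N-n-1}$ contains an $n$-simplex $\Delta$. We name its vertices $0,\dots,n$. For a simplex $\sigma$ of $L$, let $\Delta_\sigma$ be the face of $\Delta$ spanned by its colors, and put
\[
P_\sigma=\big\{x\in I^{n+1}:\ x_j=\iota(q)\text{ whenever }q\in\sigma\text{ has color }j\big\}\times\Delta_\sigma .
\]
The union $Z_0$ of these convex sets is an $n$-dimensional subcomplex of $\cT$, which is finite if $L$ is.

Define $\Phi:Z_0\to L$ on $P_\sigma$ by projecting to $\Delta_\sigma\cong\sigma$. The definitions agree on overlaps, because the coordinates $x_j$ determine the relevant vertices. The preimage of a closed simplex $\sigma$ is $\bigcup_{\sigma'\subseteq\sigma}P_{\sigma'}$. It deformation retracts onto $\{x^\sigma\}\times\Delta_\sigma\subseteq P_\sigma$ by moving $x$ linearly to a fixed point $x^\sigma$, so it is contractible. By induction over skeleta, $\Phi$ is a homotopy equivalence over every subcomplex of $L$.

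Thus $Z_0\simeq K$, and $A_0=\Phi^{-1}(L_0)$ is a contractible subcomplex. Every vertex or edge of $Z_0$ maps into the $1$-skeleton of $L$, and therefore lies in $A_0$.

Let $A$ be the union of $A_0$ and of all polyhedra of $\cT$ of dimension at most $2$ that are not contained in $Z_0$. By the previous observation, $A$ is a subcomplex containing the $1$-skeleton of $\cT$, and $A\cap Z_0=A_0$. For the second assertion of the theorem, we also add to $A$ all polyhedra disjoint from $Z_0$. In both cases $Z=Z_0\cup A$ contains the $2$-skeleton of $\cT$, so
\[
Y=T\cup(A\times[0,1])\cup(Z\times\{0\})
\]
is a pattern. As $T$ is contractible,
\[
Y\simeq Y/T\simeq Z/A=Z_0/A_0\simeq K .
\]
In the first case the cells of $Y$ have dimension at most $n+1$. In the second case, only finitely many are omitted.\qed

\section*{Proof of the main result}

Fix $\eta\le\eta_0$ with $\frac49(\eta^{-2}-2)\ge d-1$. It depends only on $d$.

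\subsection*{The complete case}
Let $Y$ be the first pattern of Theorem \ref{thm:pattern}, and let $M=M_Y$, with the metric of Theorem \ref{thm:periodic}. For large $R$, the ball of radius $R$ about a fixed point contains
\[
\{|x|\le R/8,\ s_0\le s\le R/2\}\times S^2 .
\]
Since $a_0\ge1$ and $w_0\ge s$, this set has volume at least $c(d)\eta^2R^d$. The volume bound for all centers and radii follows from the Bishop--Gromov inequality.

The manifold $V=H_Y\times D^3\simeq K$ is obtained from a half-space of dimension $d+1$ by attaching a locally finite family of handles of index at most $n+1$. Reading the handles backwards, $V$ is obtained up to homotopy from $M=\partial V$ by attaching cells of dimension at least $d-n$. So $M\to V$ is an isomorphism on $\pi_j$ for $j\le d-n-2$, and $d-n-2\ge d/2$. This proves (b).

\subsection*{The closed case}
Let $K$ be finite, and let $Y$ be the second pattern of Theorem \ref{thm:pattern}. We first construct metrics $\hat g_\delta$ on
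\[
S^d=(\RR^3\times S^N)\cup(D^{N+1}\times S^2).
\]
With $t=\delta s$ and the functions in \eqref{background}, we set
\[
\hat g_\delta=\begin{cases}
\delta^2h+\bar a^2ds_N^2&\text{on the central region, up to }s=s_0,\\
dt^2+a^2ds_N^2+\eta^2w^2ds_2^2&\text{for }s\ge s_0+1,
\end{cases}
\]
and we interpolate between the two formulas with a fixed cut-off function of $s$. After division by $\delta^2$, and in normal coordinates on $\delta^{-1}S^N$, the metrics $\hat g_\delta$ converge smoothly on compact sets to $g_{Y_0}$ as $\delta\to0$. By symmetry, $\Ric_{\hat g_\delta}\ge c\,\delta^{-2}$ up to $s=s_0+1$, for some $c>0$ and all small $\delta$.

On the remaining region, Lemma \ref{lem:background} gives $\Ric_{\hat g_\delta}\ge d-1-o(1)$. Indeed, $N+2=d-1$ and $w\le3/2$, and $u=O(\sqrt\delta)$ wherever $c_0\cot^2t<C_0$.

Next we insert the pattern. Let $\Omega\subseteq M_{Y_0}$ be a compact set outside which $g_{Y_0}$ and $g_Y$ coincide. Using the convergence above and a cut-off function supported in a larger compact set, we make $\delta^{-2}\hat g_\delta$ equal to $g_{Y_0}$ near $\Omega$. We then replace $\Omega$ by the corresponding part of $M_Y$. For small $\delta$, the Ricci curvature on the modified region is at least $c'\delta^{-2}$, with $c'>0$ independent of $\delta$. We obtain closed manifolds $(M,g_\delta)$ with $\Ric_{g_\delta}\ge d-1-o(1)$.

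The metrics $g_\delta$ converge smoothly to \eqref{join} away from $t=0$. For any small $t_0>0$, every point outside $\{t\ge t_0\}$ is within distance $t_0+O(\delta)$ of this set. Moreover, the region near $t=0$ creates no shortcuts. In fact, outside the inserted piece, whose diameter is $O(\delta)$, the coefficient of $ds_N^2$ is at least $(1-o(1))\cos^2t_0$ there, because $\bar a\ge1$. Hence
\[
(M,g_\delta)\xrightarrow{GH}X_\eta,\qquad\liminf_{\delta\to0}\vol(M,g_\delta)\ge\eta^2\,\vol(S^d).
\]
Rescaling by factors that tend to $1$, we obtain $\Ric\ge d-1$.

It remains to identify $M$. By construction, $M=\partial(W\times D^3)$, where $W\subseteq D^{N+1}$ is obtained by replacing a half-ball at the boundary with the corresponding part of $H_Y$. Thus $V=W\times D^3$ is a compact domain in $\RR^{d+1}$ with $V\simeq H_Y\simeq K$. By the Seifert--Van Kampen theorem, $\pi_1(\partial V)=\pi_1(W)$ is trivial.

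By general position, the homotopy equivalence $K\to V$ can be taken to be a piecewise linear embedding into the interior. Remove an open regular neighborhood of the image. Since the codimension is at least $3$, what remains is a simply connected cobordism between the simply connected manifolds $M_K$ and $M$. By excision and duality it is an $h$-cobordism. The $h$-cobordism theorem \cite{Milnor} gives $M\cong M_K$. Taking $v=v(d)$ small enough for both cases completes the proof.\qed

\end{document}
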